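\documentclass[leqno]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{{\mathbb{R}}}
\def\C{{\mathbb{C}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title[Stable flame balls]{Existence of stable flame balls for a system in combustion theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the thermo-diffusive system in $\R^3$, with Arrhenius kinetics of large activation energy and a linear heat loss, has nonlinearly stable flame balls for every Lewis number less than one. The perturbations need not be symmetric. We also find the two ends of the interval of heat losses in which stability holds. At one end a radial mode becomes unstable, and at the other a spherical harmonic of degree two. The main step is a proof that the reaction zone has no unstable mode when the Lewis number is less than one.
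\end{abstract}

\maketitle

\section{Introduction}

We study the stability of radial stationary solutions of
\begin{align}
\label{system}
\left\{
\begin{aligned}
u_t &= \Delta u-\eps u+vf(u) &&\hbox{in $\R^3$}\\
\ell\, v_t &= \Delta v-vf(u) &&\hbox{in $\R^3$}\\
(u,v)&\to(0,1) &&\hbox{as $|x|\to\infty$.}
\end{aligned}
\right.
\end{align}
Here $\ell>0$ is the Lewis number, $\eps>0$ measures the heat loss, and $f$ is the Arrhenius law with an ignition cut-off,
\begin{align}
\label{arrhenius}
f(u)=\eta(u)\,e^{E(u)},\qquad E(u)=\frac{N(u-1)}{1+\gamma(u-1)} .
\end{align}
We fix $\gamma\in[0,1)$, $\theta\in(0,1)$ and a $C^2$ function $\eta:\R\to[0,1]$ which vanishes exactly on $(-\infty,\theta]$ and equals $1$ in a neighborhood of $[1,\infty)$. The Zeldovich number $N$ will be large.

A \emph{flame ball} is a nonnegative radial stationary solution $(U,V)$ different from $(0,1)$. Flame balls do not depend on $\ell$, and they satisfy $U+V\le1$. Following Coville and D\'avila \cite{CD}, let $\beta$ be the largest radius at which $U=\theta$. We measure the size of a flame ball by
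$$
m=N\theta\beta\sqrt\eps .
$$

For general ignition nonlinearities and small $\eps$, two flame balls are constructed in \cite{CD}. It is conjectured there that the smaller one is unstable, and that part of the branch of larger ones is stable, at least under radial perturbations. We prove this for \eqref{arrhenius} with $N$ large, without any symmetry assumption on the perturbations, and we determine the stable part. The first result describes the branches.

\begin{thm}
\label{thm existence}
Let $M,\delta>0$ and let $N$ be large enough. If $\eps\ge(8e^{-2}+\delta)N^{-4}$ there is no flame ball. If
\begin{align}
\label{range}
e^{-M\sqrt N}\le\eps\le(8e^{-2}-\delta)N^{-4}
\end{align}
there are exactly two, a \emph{small} one with $m<2$ and a \emph{large} one with $m>2$. For both of them $m=O(\sqrt N)$ and, as $N\to\infty$,
\begin{align}
\label{curve}
\eps N^4=2m^2\exp\big(-m+O(m^2/N)+o(1)\big).
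\end{align}
\end{thm}

For $0<\ell<1$ define
$$
m_\ell=2\sqrt{\frac{1+\ell}{1-\ell}},\qquad h_\ell=2m_\ell^2e^{-m_\ell}\in(0,8e^{-2}),
$$
and for $\ell\ge1$ put $m_\ell=\infty$, $h_\ell=0$. Our main result is the following.

\begin{thm}
\label{thm stability}
Let $0<\ell<1$ and $\delta>0$. Suppose that $N$ is large enough and
\begin{align}
\label{window}
e^{-(\sqrt{15/2}-\delta)\sqrt N}\le\eps\le(h_\ell-\delta)N^{-4}.
\end{align}
Then the large flame ball $(U,V)$ is asymptotically stable up to translations. More precisely, there are $\delta_0,C>0$ with the following property. If $w_0\in (L^1\cap C_0)(\R^3;\R^2)$ and $\|w_0\|:=\|w_0\|_{L^1}+\|w_0\|_{L^\infty}\le\delta_0$, then the solution of \eqref{system} with initial value $(U,V)+w_0$ is global, and for some $x_0\in\R^3$ with $|x_0|\le C\|w_0\|$,
$$
\|(u,v)(t)-(U,V)(\cdot-x_0)\|_{L^\infty(\R^3)}\le\frac{C\|w_0\|}{\sqrt{1+t}}\qquad\forall t\ge0 .
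$$
For radial $w_0$ the same holds with $x_0=0$, and the lower bound in \eqref{window} can be replaced by the one in \eqref{range}.
\end{thm}

For example, $\eps=N^{-5}$ gives a stable flame ball for each $\ell<1$ once $N$ is large. Both constants in \eqref{window} are optimal, and so is the condition $\ell<1$ when $\eps$ is comparable to the extinction value. This is the content of the next theorem, where \emph{unstable} means that the linearized problem has an eigenvalue with positive real part.

\begin{thm}
\label{thm instability}
Let $\ell,M,\delta>0$, let $N$ be large enough and assume \eqref{range}.
\begin{itemize}
\item[a)] The small flame ball is unstable, with a radial eigenfunction.
\item[b)] If $\eps\ge(h_\ell+\delta)N^{-4}$, the large flame ball is unstable, with a radial eigenfunction.
\item[c)] If $\ell<1$ and $\eps\le e^{-(\sqrt{15/2}+\delta)\sqrt N}$, the large flame ball is unstable, with an eigenfunction of spherical degree $2$.
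\end{itemize}
\end{thm}

Thus for $\ell<1$ the stable flame balls are asymptotically those with $m_\ell<m<\sqrt{15N/2}$. In particular, stability is not gained at the turning point $m=2$. We do not treat the transitions themselves, nor the limit $\eps\to0$ with $f$ fixed.

There are two main difficulties. The first is that the reaction takes place in a thin spherical layer, which could have unstable modes of its own. The eigenvalue problem for this layer is not self-adjoint, has no maximum principle, and contains no small parameter unless $\ell$ is close to $1$. Theorem~\ref{thm layer} shows that it has no unstable mode for any $\ell<1$. The second is that the continuous spectrum reaches the origin, where the eigenvalue due to translations also lies. We deal with this by writing an integral equation for the reaction rate, which has compact support.

Section~\ref{sec apriori} describes the shape of an arbitrary flame ball, and Section~\ref{sec layer} treats the reaction zone. In Section~\ref{sec linear} we analyze the linearized problem and prove Theorem~\ref{thm instability}. Theorem~\ref{thm existence} is proved in Section~\ref{sec existence} and Theorem~\ref{thm stability} in Section~\ref{sec nonlinear}.

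We close this section with the background of the problem. System \eqref{system} is the constant density model for a premixed gas with one reaction, in which $u$ is the temperature and $v$ the concentration of the deficient reactant. Its stationary form is derived in \cite{CD}, and the same scaling places the Lewis number in front of $v_t$. Zeldovich found that spherical flames without heat loss are unstable, and suggested that radiation could stabilize them \cite{Z}. Stable flame balls were later observed in microgravity, in mixtures of low Lewis number \cite{Ronney,RWPW}.

Buckmaster, Joulin and Ronney \cite{BJR1,BJR2} explained these observations by formal asymptotics in which the reaction zone is replaced by a free boundary; see also \cite{BGR,LB}. The picture of two branches, with a stable portion bounded by radial and three-dimensional instabilities, is due to them. The leading part of \eqref{curve} and the radial dispersion relation \eqref{H} below belong to the theory of far-field losses of \cite{BJR2}. What is new here is the proof that this picture holds for the reaction-diffusion system. The possibility of fast instabilities inside a reaction zone was studied in \cite{Peters,LozB}.

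Most rigorous results concern reduced models. For free boundary problems, see \cite{BGH} for existence and \cite{GL} for instability. Rouzaud \cite{Rouzaud} proved that the radius can stabilize in Joulin's integro-differential equation with heat loss. For the reaction-diffusion system itself, besides \cite{CD}, the closest work is that of Lederman, Roquejoffre and Wolanski \cite{LRW}. They justify Joulin's equation for radial flames without heat loss, when the Lewis number is less than and close to $1$. We know of no earlier proof that a flame ball of the reaction-diffusion system is stable, even under radial perturbations.

\section{A priori estimates}
\label{sec apriori}

Until Section~\ref{sec nonlinear} we argue with sequences $N\to\infty$, $\eps\ge e^{-M\sqrt N}$, and a flame ball for each term. We omit the index and pass to subsequences freely. The constants $c,C>0$ do not depend on the index.

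The profile of the reaction zone is the positive solution of
$$
Y''=Ye^{-Y}\quad\hbox{in $\R$},\qquad Y(-\infty)=0,\quad Y(0)=1 .
$$
We write $p=Y'$, $F_0=e^{-Y}$, $W_0=Ye^{-Y}$ and $A=-\partial_x^2+F_0-W_0$. Then
\begin{align}
\label{profile}
p^2=2-2(1+Y)e^{-Y},\quad p'=W_0,\quad Ap=0,\quad p(+\infty)=\sqrt2,\quad\int_\R W_0p=1 .
\end{align}

Let $y>0$ be a radial solution of $\Delta y=Fy$ in a ball, with $F\ge0$. Then $y$ and $r^2y'$ are nondecreasing, and we have two elementary bounds. If $F\le k^2e^{-y}$, then $y''\le k^2ye^{-y}$ and so $y'\le\sqrt2k$. If $F\ge k^2$ in $[0,r_1]$, then $(ry)''\ge k^2ry$ and so
\begin{align}
\label{growth}
(ry)'\ge k\,ry,\qquad y(r)\le2y(r_1)e^{k(r-r_1)/2}\qquad\hbox{in $[0,r_1]$.}
\end{align}

\begin{lem}
\label{lem profile}
Consider a sequence of such solutions in $[0,b]$, with $y(R)=1$, $R\to\infty$ and $(1+c)R\le b\le CR$. Put $x=r-R$. Assume that $F\le Ce^{-y}$, that $F\ge c$ in $[0,R]$, and that $Fe^y\to1$ locally uniformly in $x$. Then $y\to Y$ in $C^1_{loc}$ as functions of $x$, $y\le Ce^{cx}$ for $x\le0$, and
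$$
y\ge1+cx,\qquad r^2y'=R^2\big(\sqrt2+o(1)+O(e^{-cx})\big)\qquad\hbox{in $[R,b]$.}
$$
\end{lem}

\begin{proof}[\bf Proof]
The two bounds above give $y'\le C$, and $y\le Ce^{cx}$ for $x\le0$. Hence every limit of $y$ equals $Y$. Since $r^2y'$ is nondecreasing, $y'\ge c$ in $[R,b]$. Thus $Fy\le Ce^{-c|x|}$. Now integrate $(r^2y')'=r^2Fy$ and use $\int W_0=\sqrt2$.
\end{proof}

For $\kappa>0$, a change of the units of length and time replaces $f,\eps,r$ by $f/\kappa$, $\eps/\kappa$, $\sqrt\kappa\,r$ and leaves $m$ unchanged. We call this \emph{normalizing by $\kappa$}. Set $Z=U+V$ and $y=NV$.

\begin{prop}
\label{prop apriori}
We have $m=O(\sqrt N)$, and \eqref{curve} holds. There is a radius $R$ with $y(R)=1$. After normalizing by $f(Z(R))$, Lemma~\ref{lem profile} applies with $F=f(U)$ and $b=2\beta$, and
\begin{align}
\label{scales}
R/N\to1/\sqrt2,\qquad R/\beta\to\theta,\qquad 2\eps R^4=m^2(1+o(1)).
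\end{align}
\end{prop}

\begin{proof}[\bf Proof]
\step1 As in \cite{CD}, for $r\ge\beta$ we have $rU=\theta\beta e^{-\sqrt\eps(r-\beta)}$ and $(rV)'=1$. Hence $(rZ)'(\beta)=1-m/N$. Since $\Delta Z=\eps U$, we have $0\le Z'\le\eps r/3$. So in $[0,\beta]$ we get $Z\le1-m/N$, $f(U)\le e^{-m-y}$ and $y'\le\sqrt2e^{-m/2}$. On the other hand $\beta V'(\beta)=1-V(\beta)\ge\theta$. Therefore
$$
\theta^2N^2\sqrt\eps\le\sqrt2\,me^{-m/2},
$$
which gives $m=O(\sqrt N)$. As $\eps\beta^2=m^2/(\theta N)^2$, it follows that in $[0,2\beta]$
\begin{align}
\label{Z}
N(1-Z)=m+O(m^2/N),\qquad NZ'=O(1/\beta),\qquad f(Z)=e^{-m+O(m^2/N)} .
\end{align}

\step2 Normalize for the moment by $f(Z(0))$, and let $F=f(U)$. We have $E'\ge N$ in $[\theta,1]$, and $E'(u)=N+O(\sqrt N)$ when $1-u=O(N^{-1/2})$. By \eqref{Z},
$$
F\le Ce^{-y}\ \hbox{ in $[0,2\beta]$},\qquad F\ge ce^{-y}\ \hbox{ wherever $y=O(\sqrt N)$.}
$$
Thus $y'\le C$ and $\beta\ge cN$. Also $\log\beta=O(\sqrt N)$, by the lower bound on $\eps$.

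Let $J=r^2y'$, $r_1=3\theta\beta/4$ and $y_1=y(r_1)$. By \eqref{Z}, $y(\beta)=(1-\theta+o(1))N$ and $J(\beta)=(\theta+o(1))N\beta$. From $y(\beta)\ge J(r_1)(1/r_1-1/\beta)$ we deduce $J(r_1)\le(1-c)J(\beta)$. Since $(J^2)'=2r^4Fyy'$,
$$
cN^2\beta^2\le J(\beta)^2-J(r_1)^2\le C\beta^4(1+y_1)e^{-y_1}.
$$
This shows first that $y_1=O(\sqrt N)$, and then that $F\ge ce^{-y_1}\ge cN^{3/2}\beta^{-2}$ in $[0,r_1]$. By \eqref{growth}, $y(r_1/2)\to0$. So $y(R)=1$ for some $R\in(r_1/2,\beta)$. In $[0,R]$ we have $F\ge c$, whence $y'(R)\ge c$ and $c\beta^2\le J(R)\le J(\beta)\le CN\beta$. Therefore $R$, $\beta$ and $N$ are comparable.

\step3 Now normalize by $f(Z(R))$, which changes the units by a bounded factor. By \eqref{Z}, $Fe^y\to1$ for bounded $x$, so Lemma~\ref{lem profile} applies. Moreover $\beta-R\ge cN$ because $y'\le C$. The lemma gives
$$
\beta V'(\beta)=\frac{\sqrt2R^2}{N\beta}+o(1),\qquad V(\beta)=\frac{\sqrt2R}N\Big(1-\frac R\beta\Big)+o(1).
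$$
These quantities tend to $\theta$ and $1-\theta$, and \eqref{scales} follows. In the original units \eqref{scales} reads $\eps N^4=2m^2f(Z(R))(1+o(1))$, and \eqref{Z} gives \eqref{curve}.
\end{proof}

By \eqref{curve} there is no flame ball for $\eps N^4\ge8e^{-2}+\delta$, and under \eqref{range} the number $m$ stays away from $2$. If $m>2$, then $m=\log(1/\eps)+O(\log N)$.

We keep the normalization of Proposition~\ref{prop apriori} until the end of Section~\ref{sec linear}. Put
$$
\tau=\lim m^2/N=\lim\sqrt2\,\eps R^3,
$$
$$
F=f(U),\quad W=Vf'(U),\quad P=\frac NRrV',\quad\Phi=\frac NRrU',\quad\zeta=P+\Phi .
$$
The functions $F,W$ vanish for $r\ge\beta$, and $(F,W,P)\to(F_0,W_0,p)$ locally uniformly in $x=r-R$. Moreover
\begin{align}
\label{bounds FW}
&|W|\le Ce^{-c|x|},\qquad 0\le F\le C\min(1,e^{-cx}),\qquad F\ge c\ \hbox{ for $x\le0$},\\
\label{bounds P}
&0\le P\le C\frac{r^2}{R^2}e^{cx}\ \hbox{ for $x\le0$},\qquad P=\frac Rr\big(\sqrt2+o(1)+O(e^{-cx})\big)\ \hbox{ for $x\ge0$},\\
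\label{bounds zeta}
&0\le\zeta\le C\min(\eps Rr,R/r),\qquad R\zeta\to\tau/3\ \hbox{ locally uniformly in $x$.}
\end{align}
Indeed, \eqref{bounds FW} and \eqref{bounds P} follow from Lemma~\ref{lem profile}, from $|W|\le Cye^{-y}$ and from $r^2y'=\int_0^rt^2Fy\,dt$. For \eqref{bounds zeta} use $r^2Z'=\eps\int_0^rt^2U\,dt\le\beta^2V'(\beta)$, together with $U\le CR/r$ and the fact that $U\to1$ uniformly for $x\le C$.

\section{Stability of the reaction zone}
\label{sec layer}

This section is devoted to the following result. In it $k$ is the wave number along the layer.

\begin{thm}
\label{thm layer}
Let $0<\ell<1$, $k\ge0$, $\re\lambda\ge0$ and $(\lambda,k)\ne(0,0)$. Put $\nu=\lambda+k^2$ and $\mu=\ell\lambda+k^2$. Then the only bounded solution in $\R$ of
\begin{align}
\label{inner}
\nu\phi-\phi''=\rho,\qquad\mu\psi-\psi''=-\rho,\qquad\rho=W_0\phi+F_0\psi
\end{align}
is $\phi=\psi=0$.
\end{thm}

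We will construct a combination $\chi$ of $\phi$ and $\psi$ such that
$$
\int\frac{|\rho|^2}{W_0}\le\int W_0|\phi|^2\le\int W_0|\chi|^2\le\vartheta\int\frac{|\rho|^2}{W_0},\qquad\vartheta<1 .
$$
The last inequality rests on two lemmas. Let
$$
\omega(x)=\frac1{4\cosh^2(x/2)},\qquad a=\sqrt{\frac8{3e}},\qquad W_*(x)=\frac32a^2\omega(ax).
$$

\begin{lem}
\label{lem weight}
$W_0\le W_*$ in $\R$.
\end{lem}

\begin{proof}[\bf Proof]
By \eqref{profile}, $p^2e^Y=2(e^Y-1-Y)\ge Y^2+Y^3/3$. So $L=\log W_0$ satisfies
$$
L''=-W_0\Big(1-\frac1Y+\frac{p^2e^Y}{Y^3}\Big)\le-\frac43e^L,\qquad L(0)=-1,\quad L'(0)=0 .
$$
Hence $L$ decreases away from $0$ and $(L')^2\ge\frac83(e^{-1}-e^L)$. The function $\log W_*$ has the same maximum at $0$ and satisfies this relation with equality. Separating variables gives $L\le\log W_*$.
\end{proof}

\begin{lem}
\label{lem multiplier}
Let $K:\R\to\C$ be bounded and even, with
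$$
|K(\xi)|\le\xi^{-2},\qquad\int_\R\frac{K(\xi)}{1+\pi^2\xi^2/3}\,d\xi=0 .
$$
Then the operator $g\mapsto K(-i\partial_x)(\omega g)$ has norm less than $2/3$ in $L^2(\omega\,dx)$.
\end{lem}

\begin{proof}[\bf Proof]
Write $\|\cdot\|$ for the norm of $L^2(\omega\,dx)$. We have to bound
$$
B(g_1,g_2)=\frac1{2\pi}\int K\,\widehat{\omega g_1}\,\overline{\widehat{\omega g_2}}\,d\xi .
$$
The variable $t=1/(1+e^{-x})$ satisfies $dt=\omega\,dx$ and $\omega=t(1-t)$. If $g$ has mean zero, with coefficients $g^{(j)}$ in the orthonormal Legendre basis of $L^2(0,1)$, then Legendre's equation gives
$$
\frac1{2\pi}\int\frac{|\widehat{\omega g}|^2}{\xi^2}\,d\xi=\int_0^1\Big|\int_0^tg\Big|^2\frac{dt}{t(1-t)}=\sum_{j\ge1}\frac{|g^{(j)}|^2}{j(j+1)} .
$$
So $B$ has norm at most $1/2$ on odd functions, and at most $1/6$ on even functions of mean zero. Since $K$ is even, odd and even functions do not interact. It remains to consider the constants.

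We have $\hat\omega=\pi\xi/\sinh\pi\xi$, and $\hat\omega^2\le(1+\pi^2\xi^2/3)^{-1}$ because $\sinh^2t\ge t^2+t^4/3$. By the hypotheses on $K$,
$$
|B(1,1)|\le\frac1{2\pi}\int\Big(\frac1{1+\pi^2\xi^2/3}-\hat\omega^2\Big)\frac{d\xi}{\xi^2}=1-\frac\pi{2\sqrt3}<\frac1{10}.
$$

Next let $g$ be even with mean zero, and let $I(x)=\frac12\int(|t|-|x|)^+g(t)\omega(t)\,dt$. Then $I''=\omega g$. By the Cauchy--Schwarz inequality, $|I(x)|^2$ is at most $\|g\|^2/4$ times the variance of $(|t|-|x|)^+$ with respect to $\omega\,dt$. We have $\omega(t)\le e^{-|t|}$, and for $x\ge0$ the mean of $(|t|-x)^+$ is $2\log(1+e^{-x})\ge2e^{-x}\log2$. Therefore
$$
\int_\R|I|^2\le\frac12\Big(\frac13\int|t|^3\omega\,dt-2\log^22\Big)\|g\|^2\le(2-\log^22)\|g\|^2\le1.52\,\|g\|^2 .
$$
As $\int\omega^2=1/6$, both $|B(1,g)|$ and $|B(g,1)|$ are at most $\|\omega\|_{L^2}\|I\|_{L^2}\le0.51\|g\|$.

On even functions the norm of $B$ is thus bounded by that of the matrix
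$$
\begin{pmatrix}1/10&0.51\\0.51&1/6\end{pmatrix}.
$$
This is less than $2/3$, since $(\frac23-\frac1{10})(\frac23-\frac16)=\frac{17}{60}>0.51^2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm layer}]
By conjugation we may assume $\operatorname{Im}\lambda\ge0$. Kato's inequality gives $|\psi|''\ge F_0|\psi|-CW_0$. Since $F_0\to1$ and $W_0=O(e^x)$ at $-\infty$, comparison shows that $\psi=O(e^{3x/4})$ there. The same then holds for $\rho$ and $\psi'$. At $+\infty$ we have $\rho=O(W_0)$. Since $\mu,\nu\notin(-\infty,0]$, the functions $\phi,\psi$ and their derivatives decay exponentially at both ends. These bounds justify the integrations below.

\step1 We claim that
\begin{align}
\label{step1}
\int\frac{|\rho|^2}{W_0}\le\int W_0|\phi|^2 .
\end{align}
Put $\psi=Yw$, so that $W_0\phi=\rho-W_0w$. From $\rho=\psi''-\mu\psi$ and $Y''=W_0$ we obtain
$$
\re\int\rho\bar w=\frac12\int W_0|w|^2-\int Y\big(|w'|^2+\re\mu\,|w|^2\big).
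$$
Expanding the square gives
$$
\int W_0|\phi|^2=\int\frac{|\rho|^2}{W_0}+2\int Y\big(|w'|^2+\re\mu\,|w|^2\big),
$$
which proves \eqref{step1}.

\step2 Let $z=\phi+\psi$. Then $(A+\mu)\psi=-W_0z$, and $A\ge0$ because $Ap=0$ and $p>0$. If $\lambda=0$, then $z''=k^2z$, so $z=0$ and $\psi=0$. Assume from now on that $\lambda\ne0$, and let $\Sigma$ be the closed sector $0\le\arg\le\arg\lambda$. It is a convex cone contained in the first quadrant, and it contains $\mu$ and $\nu$. Hence
\begin{align}
\label{sector}
\int W_0z\bar\phi=\int W_0|z|^2+\int A\psi\,\bar\psi+\mu\int|\psi|^2\in\Sigma .
\end{align}
Let $s=\sqrt\nu$, $\sigma=\sqrt\mu$, $a_0=\sqrt3\,a/\pi$, and define
$$
q=\frac{a_0s\sigma}{a_0+s+\sigma},\qquad\kappa=\frac{\mu+q}{\nu-\mu},\qquad\chi=\phi+\kappa z .
$$
Since $1/q=1/(s\sigma)+1/(a_0s)+1/(a_0\sigma)$, we have $q\in\Sigma$. Also $|q|\le|s\sigma|\le|\nu|$. Now $\nu-\mu=(1-\ell)\lambda$ with $\ell<1$, so $\bar\kappa\in\Sigma$. With \eqref{sector} this gives $\re\big(\kappa\int W_0z\bar\phi\big)\ge0$, and therefore
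\begin{align}
\label{step2}
\int W_0|\phi|^2\le\int W_0|\chi|^2 .
\end{align}

\step3 By \eqref{inner}, $\hat\chi=K\hat\rho$, where
$$
K(\xi)=\frac{1+\kappa}{\xi^2+\nu}-\frac\kappa{\xi^2+\mu}=\frac{\xi^2-q}{(\xi^2+\nu)(\xi^2+\mu)} .
$$
The numbers $q,\mu,\nu$ have nonnegative real parts and $|q|\le|\nu|$. So $|\xi^2-q|\le|\xi^2+\nu|$ and $|K|\le\xi^{-2}$. By residues,
$$
\int\frac{K(\xi)}{\xi^2+a_0^2}\,d\xi=\frac\pi{(s+\sigma)(s+a_0)(\sigma+a_0)}\Big(1-q\,\frac{a_0+s+\sigma}{a_0s\sigma}\Big)=0 .
$$
Thus $a^2K(a\xi)$ satisfies the hypotheses of Lemma~\ref{lem multiplier}. We apply that lemma in the variable $ax$, to $g=\rho/W_*$. Using Lemma~\ref{lem weight} twice we get, with $\vartheta<1$,
$$
\int W_0|\chi|^2\le\int W_*|\chi|^2\le\vartheta\int\frac{|\rho|^2}{W_*}\le\vartheta\int\frac{|\rho|^2}{W_0}.
$$
Together with \eqref{step1} and \eqref{step2} this forces $\rho=0$, and then $\phi=\psi=0$.
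\end{proof}

\section{The linearized problem}
\label{sec linear}

We consider perturbations equal to $e^{\lambda t}r^{-1}(\phi(r),\psi(r))$ times a spherical harmonic of degree $n$, always with $\re\lambda\ge0$. Let
$$
D_n=-\partial_r^2+\frac{n(n+1)}{r^2},\qquad\nu=\lambda+\eps,\quad\mu=\ell\lambda,\quad s=\sqrt\nu,\quad\sigma=\sqrt\mu .
$$
Let $G_\nu$ be the Green operator of $D_n+\nu$ in $(0,\infty)$, with zero value at $r=0$. Its kernel is the Laplace transform of a positive heat kernel. So it is continuous in $\re\nu\ge0$, and
$$
|G_\nu(r,t)|\le G_0(r,t)=\frac{\min(r,t)^{n+1}\max(r,t)^{-n}}{2n+1}.
$$
Integration gives
\begin{align}
\label{G0}
G_0r^{-1}=\frac r{n(n+1)},\qquad G_0r^{-2}=\frac1{n(n+1)},\qquad G_01=\frac{r^2}{(n-1)(n+2)},
\end{align}
the first two for $n\ge1$ and the last for $n\ge2$.

It is convenient to include two unknown constants $\alpha,d\in\C$ in the problem, with $\alpha=0$ if $n\ne1$ and $d=0$ if $n=1$:
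\begin{align}
\label{linear}
\phi=G_\nu(\rho-\alpha\Phi),\qquad\psi=-G_\mu(\rho+\alpha\ell P),\qquad\rho=W(\phi+d)+F\psi .
\end{align}
A \emph{mode} is a nonzero solution with $\alpha=d=0$. For $\re\lambda>0$ modes decay exponentially and are the eigenfunctions of the linearized problem. Differentiating the stationary equations shows that, for $n=1$ and every $\lambda$,
\begin{align}
\label{translation}
(\phi,\psi,\alpha)=(\Phi,P,-\lambda)
\end{align}
solves \eqref{linear}. We write
$$
z=\phi+\psi,\qquad\M=\sup_{[0,b]}|\phi|+R^2|\alpha|+|d|,\qquad L=\Big(|\lambda|+\frac{(n+1)^2}{R^2}\Big)^{-1/2}.
$$
The numbers $n$ and $\lambda$ may vary along the sequence, while $\ell$ is fixed.

\subsection{Bounds and limits}

We use the following consequence of Kato's inequality. If $(D_n+\mu+q)w=g$ with $q\ge0$ and $\re\mu\ge0$, then $(D_n+q)|w|\le|g|$. If moreover $w=o(r^{n+1})$ at infinity, then $|w|$ lies below every nonnegative supersolution which dominates it at the left endpoint.

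\begin{lem}
\label{lem bounds}
Every solution of \eqref{linear} satisfies
$$
|\psi|\le C\M\min(1,e^{cx})\ \hbox{ in $[0,b]$},\qquad|\rho|\le C\M e^{-c|x|},
$$
\begin{align}
\label{nontrivial}
\M\le C\Big(|\phi(R)|+\int|x||\rho|\,dr+R^2|\alpha|+|d|\Big).
\end{align}
If $\alpha=0$, then $|\phi|+|\psi|\le C\M$ in $(0,\infty)$.
\end{lem}

\begin{proof}[\bf Proof]
We have $(D_n+\mu+F)\psi=-W(\phi+d)-\alpha\ell P$. Fix $c$ small. Let $S_1=S_2=e^{cx}$ for $x\le0$, and $S_1=2-e^{-cx}$, $S_2=r/R$ for $x\ge0$. By \eqref{bounds FW} and \eqref{bounds P},
$$
(D_n+F)S_1\ge c^2e^{-c|x|},\qquad(D_1+F)S_2\ge C^{-1}R^{-2}P
$$
in the sense of distributions. Comparison gives the bound on $\psi$, and the bound on $\rho$ follows.

The function $w=G_\nu\rho$ is bounded, vanishes at $0$ and satisfies $|w|''\ge-|\rho|$. Hence
\begin{align}
\label{almost monotone}
-\int_0^r|\rho|\le|w|'(r)\le\int_r^\infty|\rho| ,
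\end{align}
and $\sup|w|\le|w(R)|+\int|x||\rho|$. For $n=1$ we have $|\Phi|\le CR/r$, so $|G_\nu\Phi|\le CR^2$ in $[0,b]$ by \eqref{G0}. This proves \eqref{nontrivial}. If $\alpha=0$, then $|\phi|$ and $|\psi|$ are bounded and convex for $r\ge b$, hence nonincreasing there.
\end{proof}

By dominated convergence, \eqref{nontrivial} has the following consequence.
\begin{align}
\label{vanishing}
\hbox{If $\M=1$, then $\phi,\psi$ (locally in $x$), $R^2\alpha$ and $d$ cannot all tend to $0$.}
\end{align}

\begin{lem}
\label{lem limit}
Suppose that $\M\le C$ and $L\to\infty$. Then for some $c_0\in\C$,
$$
\psi\to c_0p,\qquad z+d\to0\qquad\hbox{locally uniformly in $x$.}
$$
If $\alpha=0$ and $c_0=1$, then
\begin{align}
\label{matching}
\psi=\sqrt2+o(1)+O(e^{-cx}+x/L)\qquad\hbox{for $x\ge0$.}
\end{align}
\end{lem}

\begin{proof}[\bf Proof]
The limits of $\psi$ and $z+d$ are bounded in $\R$. The second has zero second derivative, so it is a constant $z_0$. The first satisfies $A\psi=-W_0z_0$, and its derivative tends to $0$ at $\pm\infty$. Multiplying by $p$ gives $z_0=0$. Then the Wronskian of $\psi$ and $p$ vanishes, so $\psi=c_0p$.

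If $\alpha=0$, the function $\psi-\int_r^\infty(t-r)\rho(t)\,dt$ is bounded for $r\ge R$, with second derivative $O(L^{-2})$. So its first derivative is $O(1/L)$, and \eqref{matching} follows.
\end{proof}

\subsection{Exclusion of fast modes}

\begin{prop}
\label{prop fast}
Let $\ell<1$. Along any sequence of modes, $n=o(R)$ and $\lambda=o((n+1)^2/R^2)$.
\end{prop}

\begin{proof}[\bf Proof]
Take $\M=1$.

\step1 We show that $L\to\infty$. Multiplying the equations by $\bar\phi$ and $\bar\psi$ gives
$$
\int|\phi'|^2+|\psi'|^2+\Big(|\lambda|+\frac{n(n+1)}{r^2}\Big)(|\phi|^2+|\psi|^2)\le C .
$$
If $L\to0$, then $\phi,\psi\to0$ locally uniformly in $x$, contrary to \eqref{vanishing}. If $L$ has a finite positive limit, then $(\phi,\psi)$ converges to a bounded solution of \eqref{inner}, with $k=\lim n/R$ and $(\lim\lambda,k)\neq(0,0)$. By \eqref{vanishing} it is not zero, and this contradicts Theorem~\ref{thm layer}.

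\step2 It remains to rule out $L^2\lambda\to\lambda_0\ne0$. By \eqref{vanishing}, $c_0\ne0$ in Lemma~\ref{lem limit}. After dividing by $c_0$ we may assume $c_0=1$. We pass to the limit in the variable $X=x/L$, noting that $L\le R$ and $\eps L^2\to0$.

Adding the equations gives $z''=O(L^{-2})$ for $x\ge-L/2$. So $z$ converges in $C^1_{loc}(-1/2,\infty)$ as a function of $X$. For $X<0$ the limit of $\psi$ is zero by Lemma~\ref{lem bounds}. So is the limit of $\phi$: by \eqref{almost monotone}, $|\phi(x)|\le|\phi(x')|+Ce^{cx'}$ for $x<x'<0$, and $\phi(x')\to-p(x')$. Hence the limit of $z$ satisfies $z(0)=z'(0)=0$.

For $X>0$ the limits are bounded solutions of
$$
(D+\lambda_0)\phi=0,\qquad(D+\ell\lambda_0)\psi=0,\qquad D=-\partial_X^2+\frac{q_0}{(1+q_1X)^2},
$$
with $q_0,q_1\ge0$. They decay exponentially, and $\psi(0+)=\sqrt2$ by \eqref{matching}. Since $(D+\lambda_0)z=(1-\ell)\lambda_0\psi$, we see that $z\not\equiv0$ and $(D+\ell\lambda_0)(D+\lambda_0)z=0$. Multiplying by $\bar z/\lambda_0$ and integrating over $(0,\infty)$ gives
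$$
\lambda_0^{-1}\int|Dz|^2+(1+\ell)\int Dz\,\bar z+\ell\lambda_0\int|z|^2=0 .
$$
The middle term is positive and the other two have nonnegative real part, a contradiction.
\end{proof}

\subsection{Slow modes}

\begin{lem}
\label{lem n=1}
Let $\ell<1$, $n=1$ and $\lambda=o(R^{-2})$. For large $N$, every solution of \eqref{linear} is a multiple of \eqref{translation}.
\end{lem}

\begin{proof}[\bf Proof]
Otherwise, subtracting such a multiple, we obtain solutions with $\psi(R)=0$ and $\M=1$. By Lemma~\ref{lem limit}, $\phi,\psi\to0$ locally uniformly in $x$. The resolvent identity gives
$$
z=(\mu-\nu)G_\nu G_\mu\rho-\alpha(G_\nu\Phi+\ell G_\mu P).
$$
The function $G_\mu\rho=-\psi-\alpha\ell G_\mu P$ is bounded in $[0,b]$, and by comparison it is $O(R/r)$ for $r\ge b$. By \eqref{G0}, the first term is $O(|\mu-\nu|R^2)=o(1)$ at $r=R$.

By \eqref{bounds P} and \eqref{bounds zeta}, $P(Rt)$ and $-\Phi(Rt)$ are $O(1/t)$. Both converge to $\sqrt2/t$ for $t>1$ and to $0$ for $t<1$. By scaling and dominated convergence, $R^{-2}G_\mu P(R)$ and $-R^{-2}G_\nu\Phi(R)$ tend to $\int_1^\infty\sqrt2/(3t^2)\,dt=\sqrt2/3$. Thus
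$$
z(R)=R^2\alpha\,(1-\ell)\frac{\sqrt2}3+o(1).
$$
So $R^2\alpha\to0$, which contradicts \eqref{vanishing}.
\end{proof}

The next lemma holds for every $\ell>0$.

\begin{lem}
\label{lem slow}
Let $n\ne1$, $n=o(R)$ and $\lambda=o((n+1)^2/R^2)$. For large $N$, the solutions of \eqref{linear} satisfy $\M\le C|\psi(R)|$. If $\psi(R)=p(0)$, then for $n=0$
\begin{align}
\label{disp0}
Rd-2-\frac\tau3+\sqrt2R^2(s-\sigma)=o\big(1+R|d|+R^2|s-\sigma|\big),
\end{align}
and for $n\ge2$
\begin{align}
\label{dispn}
Rd+2(n-1)-\frac{4(n^2-1)}{3(4n^2-1)}\tau+\frac{\sqrt2(1-\ell)}{4n^2-1}R^3\lambda=o\Big(n+R|d|+\frac{R^3|\lambda|}{n^2}\Big).
\end{align}
\end{lem}

\begin{proof}[\bf Proof]
\step1 Suppose $\M\le C$. The resolvent identity gives $z=(\nu-\mu)G_\nu\psi$.

If $n=0$, then $G_\nu(r,t)=s^{-1}\sinh(s\min(r,t))e^{-s\max(r,t)}$, and $\psi=\psi(b)e^{-\sigma(r-b)}$ for $r\ge b$. Since $Rs,R\sigma\to0$, we find
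\begin{align}
\label{z0}
z=(s-\sigma)\big(\psi(b)\,r+o(R)\big)\qquad\hbox{in $[0,b]$.}
\end{align}

If $n\ge2$, then $D_n(-e^{-cx})\ge c^2e^{-cx}/2$ for $r\ge R$, because $n=o(R)$. Comparison with $C_1(R/r)^n-C_2e^{-cx}$ gives $|\psi|\le C(R/r)^n$ for $r\ge R$. In particular $|\psi|\le C(R/r)^2$ everywhere. By \eqref{G0} and $G_\nu=G_0-\nu G_\nu G_0$,
\begin{align}
\label{zn}
G_0|\psi|\le CR^2/n^2,\qquad z=(\nu-\mu)\big(G_0\psi+o(R^2/n^2)\big)\qquad\hbox{in $[0,b]$.}
\end{align}

In both cases $z\to0$ in $[0,b]$, so $d\to0$ by Lemma~\ref{lem limit}. If also $\psi(R)\to0$, then $c_0=0$, and \eqref{vanishing} excludes $\M=1$. This proves $\M\le C|\psi(R)|$.

\step2 Now let $\psi(R)=p(0)$, so that $c_0=1$. We have
$$
(D_n+\mu+F-W)\psi=-W(z+d),\qquad(D_1+F-W)P=-W\zeta .
$$
Multiplying the first equation by $P$ and using the second, we obtain
\begin{align}
\label{identity}
(n-1)(n+2)\int\frac{\psi P}{r^2}+\mu\int\psi P+\int WP(z+d)-\int W\zeta\psi=0,
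\end{align}
where the second term is absent if $\mu=0$. By \eqref{profile} and \eqref{bounds zeta}, $\int WP\to1$ and $R\int W\zeta\psi\to\tau/3$.

\step3 Let $n=0$. Then $\psi'(b)=-\sigma\psi(b)=o(1/R)$ and $\psi''=\rho+o(R^{-2})$. So $\psi=\sqrt2+o(1)+O(e^{-cx})$ in $[R,b]$. By \eqref{bounds P} and \eqref{z0},
$$
R\int\frac{\psi P}{r^2}\to1,\qquad\mu\int\psi P=O(|\sigma|)=o(1/R),\qquad\int WPz=(\sqrt2+o(1))R(s-\sigma).
$$
Inserting this in \eqref{identity} gives \eqref{disp0}.

\step4 Let $n\ge2$. In the variable $X=nx/R>0$, the difference $\psi-\sqrt2(R/r)^n$ converges to a bounded solution of an equation $w''=qw$ with $q\ge0$. This limit vanishes at $X=0$ by \eqref{matching}, so it is zero. The difference is dominated by $C(1+X/2)^{-2}$, and $\int_0^R|\psi|\le C$. Hence
$$
\int_0^\infty\big|\psi-\sqrt2(R/r)^n1_{\{r>R\}}\big|\,dr=o(R/n).
$$
Using \eqref{bounds P} and the formula for $G_0$, we deduce
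$$
\int\frac{\psi P}{r^2}=\frac{2+o(1)}{(n+2)R},\qquad\int\psi P=O(R/n),\qquad G_0\psi=\frac{(\sqrt2+o(1))R^2}{4n^2-1},
$$
the last for bounded $x$. We insert this and \eqref{zn} in \eqref{identity}. Since $\nu-\mu=(1-\ell)\lambda+\eps$ and $\sqrt2\,\eps R^3\to\tau$, we obtain \eqref{dispn}.
\end{proof}

If $m$ has a finite limit, still denoted by $m$, then $\tau=0$. With $\Lambda=2R^4\lambda$, the expression $2-\sqrt2R^2(s-\sigma)$ then converges to
\begin{align}
\label{H}
H(\Lambda)=2+\sqrt{\ell\Lambda}-\sqrt{\Lambda+m^2}.
\end{align}
The zeros of $H$ with $\re\Lambda\ge0$ are the squares of the roots $S$ of
$$
(1-\ell)S^2-4\sqrt\ell\,S+m^2-4=0
$$
which lie in $|\arg S|\le\pi/4$. Let $\ell<1$ and $m>2$. Then the sum and the product of the roots are positive. The roots lie in $|\arg S|<\pi/4$ if the square of the sum exceeds twice the product, that is, if $m<m_\ell$. They lie outside $|\arg S|\le\pi/4$ if $m>m_\ell$. For $\ell\ge1$ and $m>2$, the function $H$ changes sign in $(0,\infty)$.

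\subsection{Spectral stability and instability}

\begin{prop}
\label{prop spectral}
Let $\ell<1$ and $\lim m>m_\ell$, the limit being possibly infinite. For large $N$ the following hold.
\begin{itemize}
\item[a)] There is no mode with $n=0$.
\item[b)] The only modes with $n=1$ have $\lambda=0$ and are multiples of $(\Phi,P)$. For $\lambda=0$, problem \eqref{linear} has no solution with $\alpha\ne0$.
\item[c)] If $\tau<15/2$, there is no mode with $n\ge2$.
\end{itemize}
\end{prop}

\begin{proof}[\bf Proof]
By Proposition~\ref{prop fast}, Lemmas~\ref{lem n=1} and \ref{lem slow} apply to any sequence of modes. The first of them gives b).

For $n=0$, \eqref{disp0} with $d=0$ gives $\sqrt2R^2(s-\sigma)\to2+\tau/3$. If $m$ is bounded, then $\Lambda$ is bounded because $\ell\ne1$. Its limit is a zero of $H$ with $\re\Lambda\ge0$, and there is none. If $m\to\infty$, then in the same way $\Lambda/m^2$ converges to a solution of $\Lambda_0+1=\ell\Lambda_0$ with $\re\Lambda_0\ge0$. This is impossible too.

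For $n\ge2$ we have
$$
2(n-1)-\frac{4(n^2-1)}{3(4n^2-1)}\tau=2(n-1)\Big(1-\frac{2(n+1)}{3(4n^2-1)}\tau\Big)\ge2(n-1)\Big(1-\frac{2\tau}{15}\Big).
$$
Since $\re\lambda\ge0$, the left side of \eqref{dispn} with $d=0$ has modulus at least $c(n+R^3|\lambda|/n^2)$, a contradiction.
\end{proof}

To find unstable modes we let $d$ vary. Let $n=0$ or $2$. The solutions of the differential equations in \eqref{linear} which vanish at $r=0$ depend linearly on three parameters, one of which is $d$. Problem \eqref{linear} imposes two linear conditions at $r=b$, and we add the condition $\psi(R)=p(0)$. By Lemma~\ref{lem slow}, this square system is nonsingular for $\lambda=o(R^{-2})$. It defines a continuous function $d(\lambda)$, holomorphic for $\re\lambda>0$ and real for real $\lambda$. Each zero of $d$ gives a mode.

For $n=0$ and real $\lambda\ge0$, let $\mathcal E_\ell(\lambda)$ be the determinant of the linear map
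$$
(\phi'(0),\psi'(0))\mapsto(\phi'+s\phi,\ \psi'+\sigma\psi)(b),
$$
acting on solutions of the differential equations with $d=0$ which vanish at $0$. It is zero exactly when there is a mode. The number $\mathcal E(0)=\mathcal E_\ell(0)$ does not depend on $\ell$.

For fixed $N$ and large $\lambda$ we have $\mathcal E_\ell(\lambda)>0$. Indeed, replace $(W,F)$ by $(tW,tF)$ with $0\le t\le1$. There is no mode when $\min(\nu,\mu)>\|W\|_\infty+\|F\|_\infty$, and for $t=0$ the determinant is $e^{(s+\sigma)b}$.

\begin{lem}
\label{lem sign}
If $\lim m\ne2$, then $\mathcal E(0)\ne0$ for large $N$. If moreover $m$ is bounded, then $\mathcal E(0)$ has the sign of $m-2$.
\end{lem}

\begin{proof}[\bf Proof]
At $\lambda=0$ we have $\sqrt2R^2(s-\sigma)=m(1+o(1))$, so \eqref{disp0} excludes $d=0$.

Let $m$ be bounded and take $\ell=1/2$. By Proposition~\ref{prop fast} and \eqref{disp0}, we can fix $\Lambda_1$ so large that $H(\Lambda_1)<0$ and there is no radial mode with $\lambda\ge\lambda_1:=\Lambda_1/(2R^4)$. Then $\mathcal E_{1/2}(\lambda_1)>0$. By Cramer's rule, $d/\mathcal E_{1/2}$ extends to a continuous function without zeros in $[0,\lambda_1]$. By \eqref{disp0}, $Rd(\lambda_1)\to H(\Lambda_1)<0$ and $Rd(0)\to2-m$. The claim follows.
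\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm instability}]
a) By Lemma~\ref{lem sign}, $\mathcal E_\ell(0)<0$. So $\mathcal E_\ell$ has a positive zero.

b) By \eqref{curve}, $2<\lim m<m_\ell$, so $H$ has a zero with $\re\Lambda>0$. By \eqref{disp0}, $Rd(\Lambda/(2R^4))\to H(\Lambda)$ locally uniformly. Hurwitz's theorem gives a zero of $d$ with $\re\lambda>0$.

c) Here $\tau>15/2$. For $n=2$ and $\Lambda\ge0$, \eqref{dispn} gives
$$
Rd(\Lambda/R^3)\to\frac{4\tau}{15}-2-\frac{\sqrt2(1-\ell)}{15}\Lambda .
$$
The limit changes sign, so $d$ has a positive zero.
\end{proof}

\section{Existence of solutions}
\label{sec existence}

In this section we use the original units and complete the proof of Theorem~\ref{thm existence}. After Proposition~\ref{prop apriori}, it only remains to count the flame balls under \eqref{range}. We may assume $8e^{-2}-\delta>1$.

Given $U(0)$ and $V(0)>0$, solve the radial stationary equations up to a radius $b$, and set
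$$
T_1=(rU)'(b)+\sqrt\eps\,bU(b),\qquad T_2=(rV)'(b)-1 .
$$
If $T_1=T_2=0$ and $U(b)<\theta$, the solution extends to a stationary solution of \eqref{system}, which is nonnegative by the maximum principle. Conversely, every flame ball with $\beta<b$ is a zero of $T=(T_1,T_2)$. At a flame ball, the Jacobian of $T$ with respect to $(U(0),V(0))$ is a positive multiple of $\mathcal E(0)$.

\begin{lem}
\label{lem count}
For $\eps=N^{-4}$ and $N$ large there is exactly one small and one large flame ball.
\end{lem}

\begin{proof}[\bf Proof]
Let $m_-<2<m_+$ be the roots of $2m^2e^{-m}=1$. Take $b=b_0N$ with $b_0=2m_+/\theta$. We parametrize the initial data by
$$
U(0)+V(0)=1-m'/N,\qquad V(0)=\exp(-N\varrho e^{-m'/2}),
$$
with $(m',\varrho)$ in a small fixed disc around $(m_-,m_-)$ or $(m_+,m_+)$.

As long as $|U|\le2+2b_0$, we have $Z,(rZ)'=1-m'/N+O(N^{-2})$. Then $f(U)\le e^{-y}$ and $y'\le\sqrt2$, which keeps $|U|$ below that bound. So these estimates hold in $[0,b]$.

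Let $R$ be the first radius at which $y=1$, or $R=b$ if there is none. By \eqref{growth}, $f(U)=e^{-m'}(1+o(1)+O(e^{c(r-R)}))$ in $[0,R]$. Comparing $ry$ with hyperbolic sines gives
\begin{align}
\label{position}
\log\big(y(R)/y(0)\big)=(e^{-m'/2}+o(1))R .
\end{align}
Hence $y(R)=1$ and $R/N\to\varrho$. We apply Lemma~\ref{lem profile} after normalizing by $e^{-m'}$. With $q=\sqrt2\varrho e^{-m'/2}$, it gives $(rV)'(b)\to q$ and $V(b)\to q(1-\varrho/b_0)$. So, uniformly in the disc,
$$
\big(N(T_1+T_2),\,T_2\big)\to\big(q\varrho-m'+b_0(1-q),\ q-1\big).
$$
The limit map vanishes only at the center of the disc. Its Jacobian there is $\frac12-\frac1{m_\pm}\ne0$. Therefore $T$ has degree $\pm1$ in each disc. At its zeros $U(b)\to m_\pm/b_0<\theta$, so they are flame balls.

Conversely, by Proposition~\ref{prop apriori} and \eqref{position}, the parameters $(m',\varrho)$ of any sequence of flame balls accumulate only at the two centers. By Lemma~\ref{lem sign}, all the zeros in one disc are nondegenerate and have the same index. So each disc contains exactly one.
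\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm existence}]
Fix $N$ large and let $\eps$ range over the interval \eqref{range}. The radii $\beta$ are bounded, so we may use one value of $b$ for all flame balls. The set of the corresponding triples $(\eps,U(0),V(0))$ is compact. Indeed it is bounded, and a limit point cannot be the trivial solution since $V(0)\le1/N$. On this set $m$ is continuous and different from $2$, and $\mathcal E(0)\ne0$ by Lemma~\ref{lem sign}. By the implicit function theorem, the numbers of small and of large flame balls do not depend on $\eps$. Both equal $1$ by Lemma~\ref{lem count}.
\end{proof}

\section{Nonlinear stability}
\label{sec nonlinear}

We now prove Theorem~\ref{thm stability}. By \eqref{curve} and \eqref{window}, the conclusions of Proposition~\ref{prop spectral} hold for the large flame ball when $N$ is large. From now on $N$ and $\eps$ are fixed, and constants may depend on them.

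We use the operator-valued Paley--Wiener lemma \cite[Theorem 0.7]{Pruss}. Let $X$ be a complex Banach space and $\mathcal K\in L^1(\R_+;\mathcal L(X))$, with Laplace transform $\hat{\mathcal K}$. If $I-\hat{\mathcal K}(\lambda)$ is invertible whenever $\re\lambda\ge0$, then there is $\mathcal R\in L^1(\R_+;\mathcal L(X))$ such that the solution of $g=\mathcal K*g+h$ is $g=h+\mathcal R*h$.

Write $\|g\|_T=\sup_{0\le t\le T}(1+t)^{3/2}\|g(t)\|$.

\begin{lem}
\label{lem volterra}
If in addition $\|\mathcal K(t)\|\le C(1+t)^{-3/2}$, then $\|g\|_T\le C\|h\|_T$, with $C$ independent of $T$.
\end{lem}

\begin{proof}[\bf Proof]
First, $\|g\|_{L^1(0,T)}\le C\|h\|_T$. Let $\varpi=(1+t)^{3/2}$. Then $\varpi g=\mathcal K*(\varpi g)+\varpi h+h_1$, where for any $t_0\ge1$
\begin{align*}
\|h_1(t)\|&\le\int_0^t(\varpi(t)-\varpi(t'))\|\mathcal K(t-t')\|\,\|g(t')\|\,dt'\\
&\le C\int_0^t\Big(1+\frac{(1+t')^{1/2}}{(1+t-t')^{1/2}}\Big)\|g(t')\|\,dt'\le Ct_0^{1/2}\|g\|_{L^1(0,T)}+Ct_0^{-1/2}\|g\|_T .
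\end{align*}
In the last step we split the integral at $t'=t_0$. Now apply the resolvent to the equation for $\varpi g$ and take $t_0$ large.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm stability}]
\step1 Let $B$ be a ball centered at $0$ outside which $U\le\theta/2$. Let $X=C(\bar B)$, its elements being extended by zero. Put
$$
\Omega=Vf(U),\qquad w=(u-U,v-V),\qquad\rho=vf(u)-\Omega .
$$
As long as $\|w\|_\infty$ is small, $\rho$ is supported in $B$, and
$$
w=w^0+S*\rho,\qquad S(t)\rho=\big(e^{-\eps t}e^{t\Delta}\rho,\ -\ell^{-1}e^{t\Delta/\ell}\rho\big).
$$
Here $w^0$ is the solution without reaction terms, so $\|w^0(t)\|_\infty\le C\|w_0\|(1+t)^{-3/2}$.

Let $\bar S(t)=\int_t^\infty S$. As operators from $X$ to $L^\infty(\R^3)^2$, $S$ and $\bar S$ are $O((1+t)^{-3/2})$ and $O((1+t)^{-1/2})$ respectively. On $B\times B$ the heat kernel equals $(4\pi t)^{-3/2}(1+O(1/t))$. Therefore
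\begin{align}
\label{mean zero}
\|\bar S(t)g\|_{L^\infty(B)}\le C(1+t)^{-3/2}\|g\|_X\qquad\hbox{if $\textstyle\int g=0$.}
\end{align}

For small $\xi\in\R^3$ let $w_\xi=(U,V)(\cdot-\xi)-(U,V)$ and $\rho_\xi=\Omega(\cdot-\xi)-\Omega$. Then $w_\xi=\hat S(0)\rho_\xi$. Let $J\xi=-\xi\cdot\nabla\Omega$, and let $\Pi:X\to\C^3$ be such that $J\Pi$ is the $L^2$ projection onto the range of $J$. Thus $\Pi J=I$. Define $\xi(t)$, $g(t)$ and $\tilde w(t)$ by
$$
g=\rho-\rho_\xi,\qquad\dot\xi=\Pi g,\qquad\xi(0)=0,\qquad\tilde w=w-w_\xi .
$$
Then $\frac d{dt}\rho_\xi=J\Pi g+e_1$ with $\|e_1\|_X\le C|\xi|\,\|g\|_X$, and both terms have mean zero. An integration by parts in time gives
\begin{align}
\label{wtilde}
\tilde w=w^0+S*g-\bar S*(J\Pi g+e_1).
\end{align}
Let $\mathcal A(w_1,w_2)=Vf'(U)w_1+f(U)w_2$. Since $f\in C^2$, we have $g=\mathcal A\tilde w+e_2$ with $|e_2|\le C(|\xi|+|\tilde w|)|\tilde w|$ in $B$. Hence
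\begin{align}
\label{volterra}
g=\mathcal K*g+h,\qquad\mathcal K=\mathcal A(S-\bar SJ\Pi),\qquad h=\mathcal Aw^0-\mathcal A\bar S*e_1+e_2 .
\end{align}
By \eqref{mean zero}, $\|\mathcal K(t)\|\le C(1+t)^{-3/2}$. For $t>0$, $\mathcal K(t)$ is compact and continuous in norm.

\step2 We claim that $I-\hat{\mathcal K}(\lambda)$ is invertible for $\re\lambda\ge0$. By compactness it suffices to show that it is injective. For $\lambda\ne0$, the Laplace transform of $\bar S$ is $(\hat S(0)-\hat S(\lambda))/\lambda$. Also $\mathcal A\hat S(0)J=J$, by translation invariance. Therefore
$$
I-\hat{\mathcal K}(\lambda)=\big(I-\mathcal A\hat S(\lambda)\big)\big(I+\lambda^{-1}J\Pi\big).
$$
The second factor is invertible because $\lambda\ne-1$. Each nonzero spherical harmonic component of an element of the kernel of the first factor gives a mode. So the first factor is injective by Proposition~\ref{prop spectral}.

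Now let $g=\hat{\mathcal K}(0)g$. In the notation of Section~\ref{sec linear}, the range of $J$ has degree $n=1$ and radial part $\rho_1=W\Phi+FP$. By the resolvent identity,
$$
\lambda^{-1}(\hat S(0)-\hat S(\lambda))\rho_1=(G_\nu\Phi,\ \ell G_\mu P)\to(G_\eps\Phi,\ \ell G_0P)\qquad\hbox{as $\lambda\to0$.}
$$
So each spherical harmonic component of $g$ gives a solution of \eqref{linear} with $\lambda=d=0$. For the three components of degree $1$, the numbers $\alpha$ are a fixed nonzero multiple of the coordinates of $\Pi g$. By Proposition~\ref{prop spectral}, $\Pi g=0$ and $g$ belongs to the range of $J$. Thus $g=0$.

\step3 Consider an interval $[0,T]$ on which $\|w\|_\infty$ and $\Gamma=\|g\|_T$ are small. Then $|\xi|\le C\Gamma$. From \eqref{wtilde} and \eqref{mean zero},
$$
\|\tilde w(t)\|_{L^\infty(B)}\le C\frac{\|w_0\|+\Gamma}{(1+t)^{3/2}},\qquad\|\tilde w(t)\|_{L^\infty(\R^3)}\le C\frac{\|w_0\|+\Gamma}{(1+t)^{1/2}}.
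$$
It follows that $\|h\|_T\le C\|w_0\|+C(\|w_0\|+\Gamma)^2$. Lemma~\ref{lem volterra}, applied to \eqref{volterra}, gives
$$
\Gamma\le C\|w_0\|+C(\|w_0\|+\Gamma)^2 .
$$
If $\|w_0\|$ is small, a continuity argument shows that $\Gamma$ and $\|w\|_\infty$ remain below $C\|w_0\|$ as long as the solution exists. Hence the solution is global. Since $|\dot\xi|\le C\|w_0\|(1+t)^{-3/2}$, the center $\xi(t)$ has a limit $x_0$, and $|\xi(t)-x_0|\le C\|w_0\|(1+t)^{-1/2}$. Together with the bound on $\tilde w$, this is the stated estimate.

For radial data we take for $X$ the radial functions in $C(\bar B)$, and $\Pi=0$. Then $\xi\equiv0$, and Step 2 uses only part a) of Proposition~\ref{prop spectral}, which requires no condition on $\tau$.
\end{proof}

\end{document}
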